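\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{question}[thm]{Question}

\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\Ad}{\operatorname{Ad}}

\begin{document}

\title[]{Polylogarithmically Many PPT Maps Break Entanglement}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kennedy, Manor and Paulsen showed that the powers of a unital or trace preserving PPT map approach the set of entanglement breaking maps. We prove that every composition of $1152\lceil\log_2 d\rceil^3$ PPT maps on the $d\times d$ matrices is exactly entanglement breaking. The maps may all be different and need not be normalized. The best earlier bound known to us is linear in $d$.
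\end{abstract}

\maketitle

\section{General Introduction}

A completely positive ({\it CP}) map between matrix algebras is {\it PPT} when it stays completely positive after being followed by the transpose, and it is {\it entanglement breaking} ({\it EB}) when its Choi matrix is separable. Every EB map is PPT, but the converse fails. Motivated by quantum key repeaters \cite{BCHW}, Christandl conjectured that two PPT maps always compose to an EB map. This holds on the $3\times3$ matrices \cite{CYT,CMW}, but a counterexample on the $10\times10$ matrices has recently appeared \cite{OAI}. What remains is a quantitative problem.

\begin{question}
What is the least number $N(d)$ such that every composition of $N(d)$ PPT maps on $M_d$ is entanglement breaking?
\end{question}

The early results concern powers of a single map. Kennedy, Manor and Paulsen \cite{KMP} proved that the distance from $\phi^k$ to the EB maps tends to zero when $\phi$ is PPT and either unital or trace preserving; see also \cite{LG}. Some power is in fact EB. This was shown for unital channels by Rahaman, Jaques and Paulsen \cite{RJP}, under a full rank hypothesis by Hanson, Rouz\'e and Stilck Fran\c{c}a \cite{HRSF}, and in general by Park \cite{Park}. In each case the power depends on $\phi$.

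As for uniform bounds, Christandl, M\"uller-Hermes and Wolf \cite{CMW} showed that any $d-1$ CP maps on $M_d$ which break entanglement with a qubit compose to an EB map. Their method lowers the Schmidt number by one at a time. A preprint of Bao \cite{Bao} announces that $N(d)\le 2(d-1)$. We know this preprint only by its title, as cited in \cite{Q4}, and we make no use of it.

We prove that the linear bound can be replaced by a polylogarithmic one:
\[ N(d)\le 1152\,\lceil\log_2 d\rceil^3 \qquad (d\ge2).\]
In the language of networks, if entanglement can be swapped from one end to the other of a line of $n$ PPT states, then the largest local dimension must be exponential in $n^{1/3}$. We do not decide whether $N(d)$ is bounded.

Section 2 fixes notation and collects some elementary facts. In Section 3, we show that a short string of PPT maps gives a common refinement to many decompositions of one CP map. In Section 4, we deduce that compositions of PPT channels approach the EB maps exponentially fast. In Section 5, we turn this absolute estimate into a relative one, and then remove the error altogether.

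\section{Basics}

We write $T$ for the transpose, $\Tr$ for the unnormalized trace, $\phi^*$ for the adjoint of $\phi$ with respect to the trace, and $\Ad_k(X)=kXk^*$. Positive matrices are allowed to be singular. The Choi matrix $C_\phi=\sum E_{ij}\otimes\phi(E_{ij})$ is positive exactly when $\phi$ is CP \cite{C}, and it satisfies
\begin{equation}\label{pairing}
\Tr\big(y\,\phi(x)\big)=\Tr\big((x^T\otimes y)C_\phi\big).
\end{equation}
For $k\in M_d$ put $\hat k=\sum_i e_i\otimes ke_i$. Then $\hat k\hat l^*$ is the Choi matrix of $X\mapsto kXl^*$.

By \cite{HSR}, a map is EB if and only if it has the form $X\mapsto\sum_j\Tr(a_jX)b_j$ with all $a_j,b_j$ positive. The EB maps form a closed convex cone. This cone is stable under adjoints, and under composition on either side with maps that are merely positive. The PPT maps are stable under adjoints, tensor products, and composition on either side with CP maps.

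We call a CP map {\it strict} if its Choi matrix is invertible. Such a map and its adjoint send non-zero positive matrices to invertible ones. Put $\delta(X)=\Tr(X)I$. Every PPT map $\phi$ is the limit of the strict PPT maps $\phi+t\delta$ as $t\downarrow0$.

The PPT hypothesis will always enter through the following lemma.

\begin{lemma}\label{flip}
Let $\phi$ be PPT and let $\left(\begin{smallmatrix}P&Q\\Q^*&R\end{smallmatrix}\right)\ge0$. Then
\[
\begin{pmatrix}\phi(P)&\phi(Q)\\ \phi(Q)^*&\phi(R)\end{pmatrix}\ge0
\quad\text{and}\quad
\begin{pmatrix}\phi(P)&\phi(Q)^*\\ \phi(Q)&\phi(R)\end{pmatrix}\ge0 .
\]
\end{lemma}

\begin{proof}
The first matrix is the image of the given one under $\id_2\otimes\phi$. The second is the transpose of its image under $\id_2\otimes(T\circ\phi)$.
\end{proof}

A {\it decomposition} of a positive matrix $S$ is a finite indexed family of positive matrices with sum $S$. Decompositions of a CP map into CP maps are defined in the same way. The average of the two matrices in Lemma \ref{flip} has a Hermitian corner, and such matrices supply decompositions. This is a form of a separability criterion from \cite{KCKL}.

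\begin{lemma}\label{moment}
If $\left(\begin{smallmatrix}P&Q\\Q&R\end{smallmatrix}\right)\ge0$, then $P$ has a decomposition $(P_t)$, indexed by finitely many real numbers $t$, such that $\sum tP_t=Q$ and $\sum t^2P_t\le R$.
\end{lemma}

\begin{proof}
Positivity gives $Q=P^{1/2}HP^{1/2}$ for a Hermitian operator $H$ on $\ran P$, with $P^{1/2}H^2P^{1/2}\le R$. Let $H=\sum tq_t$ be the spectral decomposition and set $P_t=P^{1/2}q_tP^{1/2}$.
\end{proof}

The next observation lets us apply these lemmas to Choi matrices. It also underlies the results on secret key in \cite{OAI,DBH}.

\begin{lemma}\label{sandwich}
Let $\phi,\phi'$ be PPT maps on $M_d$. Then the map $\Omega$ on $M_{d^2}$ defined by $\Omega(C_\theta)=C_{\phi'\circ\theta\circ\phi}$ is PPT.
\end{lemma}

\begin{proof}
By \eqref{pairing}, $\Omega=(T\circ\phi^*\circ T)\otimes\phi'$, and both factors are PPT.
\end{proof}

Until Theorem \ref{main} we assume that $d=2^\ell$ with $\ell\ge1$, and we put $m=d^2=2^{2\ell}$.

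\section{Common Refinements}

A {\it common refinement} of several decompositions of $S$ is a decomposition, indexed by the product of their index sets, that has the given ones as its marginals. Matrices do not have common refinements in general. We will count how many PPT maps have to be applied before they do.

We begin with two decompositions of two terms each. By \cite{WPF}, this case amounts to the theorem of Werner and Wolf \cite{WW} that PPT states satisfy the CHSH inequality. We include a proof, using the reduction to $2\times2$ blocks as in \cite{Mas}.

\begin{lemma}\label{binary}
Let $\phi$ be PPT, and let $(A_0,A_1)$ and $(B_0,B_1)$ be decompositions of $S$. Then their images under $\phi$ have a common refinement.
\end{lemma}

\begin{proof}
Write $A_0=S^{1/2}aS^{1/2}$ and $B_0=S^{1/2}bS^{1/2}$ with $0\le a,b\le I$. Replacing $\phi$ by $\phi\circ\Ad_{S^{1/2}}$, we may assume that $S=I$. The pairs $(A_0,B_0)$ for which the conclusion holds form a convex set, so we may assume that both are projections. In a suitable orthonormal basis, two projections are simultaneously block diagonal with real blocks of size at most two. The conclusion is additive over the blocks, and it is trivial for a block of size one. So suppose that $\phi$ is defined on $M_2$ and that the $A_i$ and $B_j$ are real symmetric.

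By Lemma \ref{flip}, we can apply Lemma \ref{moment} to
\[P=\phi(E_{11}),\qquad Q=\tfrac12\phi(E_{12}+E_{21}),\qquad R=\phi(E_{22}).\]
For real symmetric $X$ we obtain
\[\phi(X)=\sum_t(X_{11}+2tX_{12}+t^2X_{22})P_t+X_{22}\Big(R-\sum_tt^2P_t\Big).\]
After rescaling, this reads $\phi(X)=\sum_k s_k(X)R_k$ with states $s_k$ and positive matrices $R_k$. The matrices $G_{ij}=\sum_ks_k(A_i)s_k(B_j)R_k$ have the required marginals.
\end{proof}

The passage from two terms to many is familiar from the Riesz refinement property of ordered groups. The point here is that many of the binary steps can be carried out by the same map.

\begin{lemma}\label{two}
Let $\Psi$ be a composition of $8\ell-1$ PPT maps on $M_m$. Then the images under $\Psi$ of any two decompositions of a positive matrix $S\in M_m$ have a common refinement.
\end{lemma}

\begin{proof}
Let $(A_i)$ be a decomposition of $S$, with zero terms discarded. The set $\{(c_i): c_i\ge0,\ \sum c_iA_i=S\}$ is a compact polytope containing $(1,\dots,1)$. At an extreme point the $A_i$ with $c_i\ne0$ are linearly independent over $\bb R$, so there are at most $m^2$ of them. Thus $(A_i)$ is a convex combination of decompositions with at most $m^2$ non-zero terms. The conclusion is preserved by convex combinations in each of the two decompositions separately. We may therefore assume that these are $(A_u)$ and $(B_v)$, indexed by the binary words of length $a=4\ell$.

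For a shorter word $u$, let $A_u$ be the sum of the terms whose index begins with $u$, and define $B_v$ likewise. Let $\Psi_k$ be the composition of the first $k$ maps to be applied, with $\Psi_0=\id$. Let $W_k$ be the set of pairs $(u,v)$ of words of length at most $a$ such that either $|u|+|v|\le k+1$ or one of the words is empty. We claim that for $0\le k\le2a-1$ there are positive matrices $G_{u,v}$, $(u,v)\in W_k$, such that
\[G_{u,\emptyset}=\Psi_k(A_u),\qquad G_{\emptyset,v}=\Psi_k(B_v),\]
and such that each of the relations
\[G_{u,v}=G_{u0,v}+G_{u1,v},\qquad G_{u,v}=G_{u,v0}+G_{u,v1}\]
holds whenever all of its terms are defined.

For $k=0$ this is clear. To pass from $k$ to $k+1$, apply the next map to every matrix constructed so far. If $|u|+|v|=k$ and $|u|,|v|<a$, then the two relations above were available at stage $k$, and they give two binary decompositions of $G_{u,v}$. Lemma \ref{binary} provides a common refinement of their images, which we call $(G_{ui,vj})_{i,j\in\{0,1\}}$. This defines each new matrix exactly once. The only new relations are the marginal conditions for these refinements, so the claim follows.

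At stage $k=2a-1$, the matrices with $|u|=|v|=a$ form the desired refinement.
\end{proof}

\begin{cor}\label{many}
Suppose that we are given $2^r$ decompositions of a CP map $\theta$ on $M_d$. Let each of $\alpha$ and $\beta$ be a composition of at least $r(8\ell-1)$ PPT maps on $M_d$. Then the $2^r$ induced decompositions of $\alpha\circ\theta\circ\beta$ have a common refinement.
\end{cor}

\begin{proof}
Pass to Choi matrices. By Lemma \ref{sandwich}, adjoining one factor on each side of $\theta$ acts as a PPT map on $M_m$. Group the decompositions in pairs. After $8\ell-1$ such steps, Lemma \ref{two} replaces every pair by a common refinement, which halves the number of decompositions. Do this $r$ times, and then compose with any unused factors.
\end{proof}

\section{The Approximate Result}

In this section a {\it channel} is a trace preserving CP map on $M_d$. We first show that $m$ observables in the middle of a string of PPT channels can be estimated together, without changing the channel as a whole.

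\begin{lemma}\label{estimate}
Let each of $\psi$ and $\psi'$ be a composition of $16\ell^2$ PPT channels, and let $H_1,\dots,H_m\in M_d$ be Hermitian. Then there are a decomposition $(\xi_\lambda)$ of $\psi'\circ\psi$ and real numbers $t_i(\lambda)$ such that, for every $i$,
\[\sum_\lambda t_i(\lambda)\,\xi_\lambda^*(I)=\psi^*(H_i),\qquad
\sum_\lambda t_i(\lambda)^2\,\xi_\lambda^*(I)\le\psi^*(H_i^2).\]
\end{lemma}

\begin{proof}
Write $\psi=\phi\circ\beta$ and $\psi'=\alpha\circ\phi'$, where $\phi$ and $\phi'$ are single factors, and let $\Omega$ be as in Lemma \ref{sandwich}. Put $J_i(X)=\frac12(H_iX+XH_i)$. Apply Lemma \ref{flip} to $\Omega$ with $P=\hat I\hat I^*$, $Q=\hat I\hat H_i^*$ and $R=\hat H_i\hat H_i^*$, and average the two conclusions. This gives
\[\begin{pmatrix}\Omega(C_{\id})&\Omega(C_{J_i})\\ \Omega(C_{J_i})&\Omega(C_{\Ad_{H_i}})\end{pmatrix}\ge0 .\]
For each $i$, Lemma \ref{moment} now yields a decomposition of $\phi'\circ\phi$ indexed by real numbers.

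There are $2^{2\ell}$ of these decompositions, and $16\ell^2-1\ge2\ell(8\ell-1)$. By Corollary \ref{many}, the induced decompositions of $\psi'\circ\psi$ have a common refinement $(\xi_\lambda)$. Let $t_i(\lambda)$ be the $i$th coordinate of $\lambda$. Then
\[\sum_\lambda t_i(\lambda)\xi_\lambda=\psi'\circ J_i\circ\psi,\]
and the map $\psi'\circ\Ad_{H_i}\circ\psi-\sum_\lambda t_i(\lambda)^2\xi_\lambda$ is CP. Take adjoints and evaluate at $I$, using that $\psi'$ preserves the trace.
\end{proof}

Next we introduce a quantity that will be cut in half by each block of channels. It is a quadratic analogue of the convex roof of classical correlation, and our use of it is modelled on Yang's proof of the monogamy of entanglement \cite{Y}.

Fix a basis $a_1,\dots,a_m$ of $M_d$ consisting of Hermitian matrices with $\Tr(a_ia_j)=\delta_{ij}$. Recall that $\sum a_i^2=dI$. For positive $\omega\in M_d\otimes M_d$ and a tuple $H=(H_1,\dots,H_m)$ of Hermitian matrices, set
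\[F(\omega,H)=\sum_i\Tr\big(\omega\,(2a_i\otimes H_i-I\otimes H_i^2)\big).\]
Let $f(\omega)$ be the supremum of $F(\omega,H)$ over all such tuples, and let $f_0(\omega)$ be the supremum over tuples of real scalars. Finally, put
\[g=f-f_0,\qquad \tilde g(\omega)=\inf\sum_\lambda g(\omega_\lambda),\]
where the infimum runs over all decompositions $(\omega_\lambda)$ of $\omega$. These functions are positively homogeneous, and $\tilde g$ is subadditive. Since $(a_i\otimes I-I\otimes H_i)^2\ge0$, we have
\begin{equation}\label{bounded}
0\le\tilde g(\omega)\le g(\omega)\le d\,\Tr(\omega).
\end{equation}
For a map $\xi$ on $M_d$ we abbreviate $(\id\otimes\xi)(\omega)$ to $\xi\omega$.

\begin{lemma}\label{faithful}
Every density matrix $\omega$ lies within Hilbert--Schmidt distance $\tilde g(\omega)^{1/2}$ of a separable density matrix.
\end{lemma}

\begin{proof}
Let $\omega^{(1)},\omega^{(2)}$ be the marginals of $\omega$, and put $t_i=\Tr(\omega^{(1)}a_i)$. Then $f_0(\omega)=\sum t_i^2$. Write
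\[\omega-\omega^{(1)}\otimes\omega^{(2)}=\sum_i a_i\otimes\Delta_i,\]
where the $\Delta_i$ are Hermitian and have trace zero. Taking $H_i=t_iI+\Delta_i$ gives
\[F(\omega,H)=\sum_i\Big(t_i^2+2\Tr(\Delta_i^2)-\Tr(\omega^{(2)}\Delta_i^2)\Big).\]
As $\omega^{(2)}\le I$, it follows that $g(\omega)\ge\|\omega-\omega^{(1)}\otimes\omega^{(2)}\|_2^2$.

Now suppose that $\omega=\sum p_\lambda\omega_\lambda$ is a convex combination of density matrices. The distance from $\omega$ to $\sum p_\lambda\,\omega_\lambda^{(1)}\otimes\omega_\lambda^{(2)}$ is at most
\[\sum p_\lambda\, g(\omega_\lambda)^{1/2}\le\Big(\sum g(p_\lambda\omega_\lambda)\Big)^{1/2}.\]
Take the infimum, and use the compactness of the set of separable density matrices.
\end{proof}

\begin{lemma}\label{half}
If $\gamma$ is a composition of $32\ell^2$ PPT channels, then $\tilde g(\gamma\omega)\le\frac12\tilde g(\omega)$ for every positive $\omega$.
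\end{lemma}

\begin{proof}
We first note that if $(\xi_\lambda)$ is a decomposition of a channel, then
\begin{equation}\label{monotone}
f(\omega)\ge\sum_\lambda f(\xi_\lambda\omega).
\end{equation}
Indeed, given tuples $H^\lambda$, put $H_i=\sum_\lambda\xi_\lambda^*(H_i^\lambda)$. The map $(X_\lambda)\mapsto\sum\xi_\lambda^*(X_\lambda)$ is unital and CP, so the Schwarz inequality gives $H_i^2\le\sum_\lambda\xi_\lambda^*((H_i^\lambda)^2)$. Hence $F(\omega,H)\ge\sum_\lambda F(\xi_\lambda\omega,H^\lambda)$, which proves \eqref{monotone}.

Write $\gamma=\psi'\circ\psi$ with $16\ell^2$ factors in each half. Given any tuple $H$, choose $\xi_\lambda$ and $t(\lambda)=(t_i(\lambda))_i$ as in Lemma \ref{estimate}. Then
\[\sum_\lambda f_0(\xi_\lambda\omega)\ge\sum_\lambda F(\xi_\lambda\omega,t(\lambda))\ge F(\psi\omega,H).\]
Since $(\xi_\lambda\omega)$ is a decomposition of $\gamma\omega$, inequality \eqref{monotone} yields
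\[f(\omega)\ge\sum_\lambda g(\xi_\lambda\omega)+\sum_\lambda f_0(\xi_\lambda\omega)\ge\tilde g(\gamma\omega)+F(\psi\omega,H).\]
Taking the supremum over $H$, and applying \eqref{monotone} to the single channel $\psi'$, we get
\[f(\omega)\ge\tilde g(\gamma\omega)+f(\psi\omega)\ge\tilde g(\gamma\omega)+f(\gamma\omega).\]
The function $f_0$ depends only on the first marginal, so $f_0(\omega)=f_0(\gamma\omega)$. Subtracting this number gives $g(\omega)\ge2\tilde g(\gamma\omega)$. To finish, apply this to each term in a decomposition of $\omega$ and use the subadditivity of $\tilde g$.
\end{proof}

We will need the theorem of Gurvits and Barnum \cite{GB} that $I\otimes I+\Delta$ is separable whenever $\Delta\in M_d\otimes M_d$ is Hermitian and $\|\Delta\|_2\le1$.

\begin{prop}\label{approx}
Let $k\ge1$, let $\gamma$ be a composition of $32\ell^2k$ strict PPT maps on $M_d$, and put $\varepsilon=d^{3/2}2^{-k/2}$. Then for every positive invertible $y\in M_d$, the map
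\[X\mapsto\gamma(X)+\varepsilon\Tr(yX)\,\gamma(y^{-1})\]
is entanglement breaking.
\end{prop}

\begin{proof}
First let $\gamma_0$ be a composition of $n=32\ell^2k$ PPT channels. Starting from the density matrix $C_{\id}/d$, inequality \eqref{bounded} and Lemma \ref{half} give $\tilde g(C_{\gamma_0}/d)\le d\,2^{-k}$. By Lemma \ref{faithful}, $C_{\gamma_0}=\sigma+\Delta$ with $\sigma$ separable and $\|\Delta\|_2\le\varepsilon$. Hence $C_{\gamma_0}+\varepsilon I\otimes I$ is separable, that is, $\gamma_0+\varepsilon\delta$ is EB. Taking adjoints, the same is true for a composition of $n$ unital PPT maps.

Now write $\gamma=\phi_n\circ\dots\circ\phi_1$, and set $b_0=y^{-1}$ and $b_j=\phi_j(b_{j-1})$. These matrices are invertible, and the maps $\Ad_{b_j^{-1/2}}\circ\phi_j\circ\Ad_{b_{j-1}^{1/2}}$ are unital and PPT. Therefore
\[\Ad_{b_n^{-1/2}}\circ\gamma\circ\Ad_{b_0^{1/2}}+\varepsilon\delta\]
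is EB. Compose with $\Ad_{b_n^{1/2}}$ on the left and with $\Ad_{b_0^{-1/2}}$ on the right.
\end{proof}

\section{The Exact Result}

A small absolute error is not enough on its own. For instance, the map on $M_2$ that multiplies the off-diagonal entries by a small $t>0$ is close to an EB map, yet none of its powers is EB. The situation is different when the error is dominated by the map itself.

Say that a map $\gamma$ is {\it almost entanglement breaking} if there is an EB map $\eta$ such that $\gamma+\eta$ is EB and $\gamma-\eta$ is positive.

\begin{lemma}\label{almost}
The composition of two almost entanglement breaking maps is entanglement breaking.
\end{lemma}

\begin{proof}
With the obvious notation,
\[\gamma_2\circ\gamma_1=\tfrac12(\gamma_2-\eta_2)\circ(\gamma_1+\eta_1)+\tfrac12(\gamma_2+\eta_2)\circ(\gamma_1-\eta_1)+\eta_2\circ\eta_1 .\]
In each summand one factor is EB and the other is positive.
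\end{proof}

To produce such maps, we will cut a composition of PPT maps into pieces and use Proposition \ref{approx} with a different $y$ after each piece. The next lemma makes one cut. The decomposition in it comes from the measurement of Fuchs and Caves \cite{FC} that attains the fidelity, and the trace norm estimate is in the spirit of the bounds on secret key in \cite{OAI,DBH}.

\begin{lemma}\label{split}
Let $\psi=\phi'\circ\phi$, where $\phi,\phi'$ are PPT maps on $M_d$ and $\phi'$ is strict. Let $x,x',y,y'\in M_d$ be positive and invertible. Then there are a decomposition $(\psi_\nu)$ of $\psi$ and numbers $s_\nu>0$ such that
\[\sum_\nu\Tr\big((y+s_\nu^{-1}y')\,\psi_\nu(x+s_\nu x')\big)\le2\Tr\big(y\,\psi(x)\big)+2\Tr\big(y'\psi(x')\big).\]
\end{lemma}

\begin{proof}
We may assume that $\psi\ne0$. Put $Z=C_\psi$, $A=(x')^T\otimes y$ and $B=x^T\otimes y'$. Expanding the left side and using \eqref{pairing}, we see that it suffices to find a decomposition $(Z_\nu)$ of $Z$ and numbers $s_\nu>0$ with
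\begin{equation}\label{cross}
\sum_\nu\big(s_\nu\Tr(AZ_\nu)+s_\nu^{-1}\Tr(BZ_\nu)\big)\le\Tr\big(y\,\psi(x)\big)+\Tr\big(y'\psi(x')\big).
\end{equation}
The operators $A_0=Z^{1/2}AZ^{1/2}$ and $B_0=Z^{1/2}BZ^{1/2}$ are invertible on $\ran Z$. On this space define
\[S=A_0^{-1/2}\big(A_0^{1/2}B_0A_0^{1/2}\big)^{1/2}A_0^{-1/2},\]
so that $SA_0S=B_0$. Let $S=\sum s_\nu q_\nu$ be the spectral decomposition and set $Z_\nu=Z^{1/2}q_\nu Z^{1/2}$. The left side of \eqref{cross} then equals
\[\Tr(A_0S)+\Tr(B_0S^{-1})=2\Tr\Big(\big(A_0^{1/2}B_0A_0^{1/2}\big)^{1/2}\Big)=2\|A^{1/2}ZB^{1/2}\|_1 .\]
The last equality holds because $A_0B_0$ and $A^{1/2}ZBZA^{1/2}$ have the same non-zero eigenvalues.

To bound this norm, put $b=(\phi')^*(y)$, $b'=(\phi')^*(y')$ and $Y=b^{-1}b'$. Then $Y$ is similar to a positive invertible matrix, and $Y^*b=bY=b'$. For $t\ge0$ set $k_t=Ye^{-tY}$ and $l_t=e^{-tY}$. We have $k_t^*bk_t=bY^2e^{-2tY}$ and $l_t^*b'l_t=bYe^{-2tY}$, so
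\begin{equation}\label{integrals}
\int_0^\infty k_t^*bk_t\,dt=\frac{b'}2,\qquad\int_0^\infty l_t^*b'l_t\,dt=\frac b2 .
\end{equation}
With $\Omega$ as in Lemma \ref{sandwich}, let
\[P_t=\Omega(\hat k_t\hat k_t^*),\qquad Q_t=\Omega(\hat k_t\hat l_t^*),\qquad R_t=\Omega(\hat l_t\hat l_t^*).\]
The derivative of $R_t$ is $-(Q_t+Q_t^*)$, while $R_0=Z$ and $R_t\to0$ as $t\to\infty$. Hence
\[Z=\int_0^\infty(Q_t+Q_t^*)\,dt .\]

Recall that $\left(\begin{smallmatrix}P&Q\\Q^*&R\end{smallmatrix}\right)\ge0$ implies $\|Q\|_1\le\frac12(\Tr P+\Tr R)$. Apply Lemma \ref{flip} to $\Omega$, and multiply each of the two resulting matrices on both sides by $A^{1/2}\oplus B^{1/2}$. It follows that both $A^{1/2}Q_tB^{1/2}$ and $A^{1/2}Q_t^*B^{1/2}$ have trace norm at most $\frac12(\Tr(AP_t)+\Tr(BR_t))$. By \eqref{pairing},
\[\Tr(AP_t)=\Tr\big(k_t^*bk_t\,\phi(x')\big),\qquad\Tr(BR_t)=\Tr\big(l_t^*b'l_t\,\phi(x)\big).\]
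Integrating and using \eqref{integrals}, we obtain
\[2\|A^{1/2}ZB^{1/2}\|_1\le\Tr\big(b'\phi(x')\big)+\Tr\big(b\,\phi(x)\big),\]
which is \eqref{cross}.
\end{proof}

Common refinements allow us to double the number of pairs $(x,y)$ at a fixed cost.

\begin{lemma}\label{weights}
Let $r\ge0$ and let $\psi$ be a composition of $16\ell r$ strict PPT maps on $M_d$. Let $x_i,y_i$, $1\le i\le2^r$, be positive invertible matrices. Then there are a decomposition $(\psi_\lambda)$ of $\psi$ and numbers $t_i(\lambda)>0$ such that the matrices
\[X_\lambda=\sum_it_i(\lambda)\,x_i,\qquad Y_\lambda=\sum_it_i(\lambda)^{-1}y_i\]
satisfy
\[\sum_\lambda\Tr\big(Y_\lambda\,\psi_\lambda(X_\lambda)\big)\le2^r\sum_i\Tr\big(y_i\,\psi(x_i)\big).\]
\end{lemma}

\begin{proof}
For $r=0$, where $\psi=\id$, take the decomposition with one term. Assume the result for $r$, and consider $2^{r+1}$ pairs. Write
\[\psi=\phi'\circ\phi\circ\alpha\circ\theta\circ\beta,\]
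where $\phi,\phi'$ are single factors, each of $\alpha,\beta$ has $8\ell-1$ factors, and $\theta$ has $16\ell r$ factors.

Apply the inductive hypothesis to $\theta$ and the positive invertible matrices $\beta(x_i)$ and $(\phi'\circ\phi\circ\alpha)^*(y_i)$, once for the first half of the indices and once for the second. We get two decompositions $(\theta_\lambda)$ and $(\theta'_\mu)$ of $\theta$, with weights $t_i(\lambda)$ on the first half and $t_i'(\mu)$ on the second. Use these weights to form sums $X_\lambda,Y_\lambda$ and $X'_\mu,Y'_\mu$ of the original matrices $x_i,y_i$ over the respective halves.

By Corollary \ref{many}, the decompositions $(\alpha\circ\theta_\lambda\circ\beta)$ and $(\alpha\circ\theta'_\mu\circ\beta)$ have a common refinement $(\xi_{\lambda\mu})$. Put $\psi_{\lambda\mu}=\phi'\circ\phi\circ\xi_{\lambda\mu}$. The marginal conditions and the inductive hypothesis give
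\[\sum_{\lambda,\mu}\Big(\Tr\big(Y_\lambda\psi_{\lambda\mu}(X_\lambda)\big)+\Tr\big(Y'_\mu\psi_{\lambda\mu}(X'_\mu)\big)\Big)\le2^r\sum_{i=1}^{2^{r+1}}\Tr\big(y_i\,\psi(x_i)\big).\]
Since $\phi\circ\xi_{\lambda\mu}$ is PPT, Lemma \ref{split} applies to $\psi_{\lambda\mu}$ and the matrices $X_\lambda,X'_\mu,Y_\lambda,Y'_\mu$. It produces pieces $\psi_{\lambda\mu\nu}$ and numbers $s_{\lambda\mu\nu}>0$. Give the piece $\psi_{\lambda\mu\nu}$ the weights $t_i(\lambda)$ on the first half of the indices and $s_{\lambda\mu\nu}t'_i(\mu)$ on the second. Summing the inequalities from Lemma \ref{split} over $\lambda$ and $\mu$ proves the result for $r+1$.
\end{proof}

We now choose $m$ pairs that control all the others, by the maximal determinant argument that is used to construct Auerbach bases.

\begin{prop}\label{dominate}
Let $\psi$ be a composition of $32\ell^2$ strict PPT maps on $M_d$. Then there are a decomposition $(\psi_\lambda)$ of $\psi$ and positive invertible matrices $Y_\lambda$ such that, for the EB map
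\[\theta(X)=\sum_\lambda\Tr\big(Y_\lambda\psi_\lambda(X)\big)\,Y_\lambda^{-1},\]
the map $2d^6\psi-\theta$ is positive.
\end{prop}

\begin{proof}
For a non-zero product vector $p=\bar u\otimes v$ we have $\langle p,C_\psi p\rangle=\langle v,\psi(uu^*)v\rangle>0$. So the set $\Sigma$ of product vectors with $\langle p,C_\psi p\rangle=1$ is compact and spans $\bb C^d\otimes\bb C^d$. Choose $p_i=\bar u_i\otimes v_i$ in $\Sigma$, $1\le i\le m$, so as to maximize $|\det(p_1,\dots,p_m)|$. By Cramer's rule, every $p\in\Sigma$ has the form $\sum c_ip_i$ with $|c_i|\le1$.

Choose invertible matrices $x_i\ge u_iu_i^*$ and $y_i\ge v_iv_i^*$ such that $\Tr(y_i\psi(x_i))\le2$, and apply Lemma \ref{weights} with $r=2\ell$ to obtain $\psi_\lambda$, $X_\lambda$ and $Y_\lambda$. From $Y_\lambda\ge t_i(\lambda)^{-1}v_iv_i^*$ we get $\langle v_i,Y_\lambda^{-1}v_i\rangle\le t_i(\lambda)$. Consequently,
\begin{align*}
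\sum_i\langle p_i,C_\theta p_i\rangle
&\le\sum_{\lambda,i}t_i(\lambda)\Tr\big(Y_\lambda\psi_\lambda(x_i)\big)\\
&=\sum_\lambda\Tr\big(Y_\lambda\psi_\lambda(X_\lambda)\big)\le2m^2 .
\end{align*}
As $C_\theta\ge0$, the Cauchy--Schwarz inequality shows that for every $p\in\Sigma$,
\[\langle p,C_\theta p\rangle\le\Big(\sum_i|c_i|^2\Big)\sum_i\langle p_i,C_\theta p_i\rangle\le2m^3=2d^6 .\]
By homogeneity, $\langle v,\theta(uu^*)v\rangle\le2d^6\langle v,\psi(uu^*)v\rangle$ for all $u$ and $v$.
\end{proof}

We can now drop the assumption that $d$ is a power of two.

\begin{thm}\label{main}
Let $d\ge2$ and $\ell=\lceil\log_2d\rceil$. If $n\ge192\,\ell^2(5\ell+1)$, then every composition of $n$ PPT maps between matrix algebras of size at most $d$ is entanglement breaking. In particular,
\[N(d)\le1152\,\lceil\log_2d\rceil^3 .\]
\end{thm}

\begin{proof}
Regard each algebra as a corner of $M_{2^\ell}$, and extend each map by first compressing to its domain. The extended maps are PPT, and the original composition is a corner of the new one. So we may assume that all of the maps act on $M_d$ with $d=2^\ell$. Since the EB maps form a closed set that is stable under composition with CP maps, we may also assume that the factors are strict and that $n=192\,\ell^2(5\ell+1)$.

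By Lemma \ref{almost}, it is enough to show that a composition $\gamma$ of
\[n/2=32\ell^2(15\ell+2)+32\ell^2\]
strict PPT maps is almost entanglement breaking. Write $\gamma=\psi'\circ\psi$, where $\psi$ has $32\ell^2$ factors and $\psi'$ has $32\ell^2k$ factors, with $k=15\ell+2$. Then
\[\varepsilon=d^{3/2}2^{-k/2}=\frac1{2d^6}.\]
Take $\psi_\lambda$, $Y_\lambda$ and $\theta$ from Proposition \ref{dominate}, and put $\eta=\varepsilon\,\psi'\circ\theta$. This map is EB, and $\gamma-\eta=\psi'\circ(\psi-\varepsilon\theta)$ is positive. Moreover, $\gamma+\eta=\sum_\lambda\tau_\lambda\circ\psi_\lambda$, where
\[\tau_\lambda(X)=\psi'(X)+\varepsilon\Tr(Y_\lambda X)\,\psi'(Y_\lambda^{-1}).\]
Each $\tau_\lambda$ is EB by Proposition \ref{approx}, and hence so is $\gamma+\eta$.
\end{proof}

\begin{cor}
Let $d\ge2$ and let $\phi$ be any PPT map on $M_d$. Then $\phi^n$ is entanglement breaking for all $n\ge1152\lceil\log_2d\rceil^3$.
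\end{cor}

\begin{remark}
The corollary contains the asymptotic theorem of \cite{KMP}, as well as the theorems of \cite{RJP,HRSF,Park} that a PPT map has an EB power. We have not tried to optimize the constant. The bound of Theorem \ref{main} is smaller than $2(d-1)$ for every $d\ge2^{23}$, but the linear bound is better in small dimensions. In the other direction, the only lower bound known to us is $N(d)\ge3$, which holds for $d\ge10$ by \cite{OAI}. In particular, the PPT-cubed conjecture discussed in \cite{Park} is not settled here.
\end{remark}

\end{document}
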